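\documentclass[12pt]{article}

\title{Prescribing speed and entropy of random walks on groups without regularity assumptions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,amsfonts,enumerate}

\newcounter{quest}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[quest]{Question}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\pr}{{\mathbf P}}
\newcommand{\ev}{{\mathbf E}}
\newcommand{\tube}{{\mathcal T}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, all speed functions of random walks on infinite finitely generated groups. For every speed function $f\succeq n^{3/4}$ we also determine, up to one logarithmic factor, which entropy functions can accompany it, and we show that this factor cannot be reduced in general. The examples are solvable, and no regularity is assumed. Finally, for every $\varepsilon>0$ we construct a random walk with entropy $\asymp\sqrt n$ and speed $\succeq n^{2/3-\varepsilon}$. Its group has intermediate growth at most $\exp(Cr^{3/4+\varepsilon})$, which for small $\varepsilon$ is slower than that of the first Grigorchuk group.
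\end{abstract}

\section{Introduction.}\label{s:intro}

Let $G$ be an infinite group with a fixed finite generating set and word length $|\cdot|$. A random walk $X_n$ on $G$ will always start at the identity and have a symmetric step distribution whose support is finite and generates $G$. We consider two functions of the walk:
\begin{enumerate}
\item Its \textbf{speed} $L(n)=\ev|X_n|$.
\item Its \textbf{entropy} $H(n)=H(X_n)$, the Shannon entropy of the law of $X_n$.
\end{enumerate}
The notation $f\preceq g$ means that $f/g$ is bounded, and $f\asymp g$ means that $f/g$ and $g/f$ are both bounded. Every random walk satisfies
\begin{equation}\label{e:classical}
L(n)\succeq\sqrt n,\qquad H(n)\preceq L(n)\preceq\sqrt{nH(n)}
\end{equation}
(see \cite{LP} for the first bound and \cite{E1} for the others). We say that a pair $(f,h)$ is \textbf{realized} on $G$ if some random walk on $G$ has $L\asymp f$ and $H\asymp h$. Extending a problem of Vershik on each function separately, Amir \cite{A} asked:

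\begin{question}
Which pairs $(f,h)$ are realized on some group?
\end{question}

Call $f:[1,\infty)\to[1,\infty)$ \textbf{admissible} if $f(1)=1$ and both $f(x)$ and $x/f(x)$ are non-decreasing. Admissibility is not a restriction, since every speed or entropy function is equivalent to an admissible one (Lemma \ref{l:admissible}).

The closest earlier results are the following.
\begin{enumerate}
\item Using the groups of Amir and Vir\'ag \cite{AV}, Amir \cite{A} realized $(f,h)$ when
\begin{equation}\label{e:amir}
\frac{f(n)^2}{n}\log(n+1)\preceq h(n)\preceq f(n),
\end{equation}
provided that $a^{3/4}\le f(ax)/f(x)\le a^\gamma$ for some $\gamma<1$ and all $a,x\ge1$, and likewise for $h$.
\item Brieussel and Zheng \cite{BZ} realized $(f,f)$ for every admissible $f$ such that $f(x)/\sqrt x$ is non-decreasing. They also realized sufficiently regular speeds below $n^{3/4}$ with entropy between $\sqrt n$ and $\sqrt n\log^2n$. By taking products they proved Amir's conjecture on pairs of exponents in $[\frac12,1]$.
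\end{enumerate}

Our main theorem removes the regularity assumptions and the exponent $\gamma$ from Amir's theorem and improves its logarithm. It also shows that a logarithm is needed: the relations \eqref{e:classical} are not the only constraint. For admissible $f$ put
$$
D(n)=1+\Big(\text{total variation of }\ \frac{f(x)^2}{x}\ \text{ on }[1,n]\Big).
$$

\begin{theorem}\label{t:main}
Let $f$ and $h$ be admissible, with $f(n)\succeq n^{3/4}$.
\begin{enumerate}[(1)]
\item The pair $(f,h)$ is realized on a solvable group whenever
$$
D(n)\log\Big(2+\frac{f(n)}{D(n)}\Big)\preceq h(n)\preceq f(n).
$$
\item If $(f,h)$ is realized on any group, then
$$
D(n)\preceq\sum_{j=1}^n\frac{f(j)^2}{j^2}\preceq h(n)\preceq f(n).
$$
\item There is such an $f$, with $f(x)/\sqrt x$ non-decreasing, for which no pair $(f,h)$ with $h=o\big(D\log(2+f/D)\big)$ is realized.
\end{enumerate}
\end{theorem}

When $f(x)/\sqrt x$ is non-decreasing we have $D(n)=f(n)^2/n$, and the condition in (1) becomes
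$$
\frac{f(n)^2}{n}\log\Big(2+\frac n{f(n)}\Big)\preceq h(n)\preceq f(n),
$$
which is implied by \eqref{e:amir}. For instance, speed $n/\log n$ is compatible with every admissible entropy between $n\log\log n/\log^2n$ and $n/\log n$. Clause (3) says that the logarithm is optimal for the class of all $f$. We do not know whether it is needed for each $f$, in particular for $f(n)=n^\beta$.

For the speed alone the answer is complete.

\begin{theorem}\label{t:speed}
A function $f$ is equivalent to the speed of a random walk on an infinite group if and only if it is equivalent to an admissible function and $f(n)\succeq\sqrt n$. In that case $(f,f)$ is realized on a solvable group.
\end{theorem}

This also describes all entropy functions that are $\succeq\sqrt n$. Our last result concerns the boundary case $H\asymp\sqrt n$, where no logarithm can be spared and a different construction is needed. Let $\vol(r)$ be the number of elements of length at most $r$.

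\begin{theorem}\label{t:edge}
For every $\varepsilon>0$ there is a group of intermediate growth with $\log\vol(r)\preceq r^{3/4+\varepsilon}$, carrying a random walk with
$$
H(n)\asymp\sqrt n,\qquad L(n)\succeq n^{2/3-\varepsilon}.
$$
For this $L$, every pair $(L,h)$ with $h$ admissible and $\sqrt n\preceq h\preceq L$ is realized.
\end{theorem}

The first Grigorchuk group has $\log\vol(r)=r^{\alpha_0+o(1)}$ with $\alpha_0=0.7674\ldots$ \cite{Bar,EZ}, and this was the smallest known intermediate growth \cite{Gri}. Theorem \ref{t:edge} therefore answers \cite[Problem 2]{GS}, which asks for a group of smaller superpolynomial growth.

\section{Permutational wreath products and diagonal products.}\label{s:groups}

The groups for Theorems \ref{t:main} and \ref{t:speed} are diagonal products of lamplighter groups in which two kinds of generators act far apart. This device, and the use of dihedral groups acting on three-dimensional grids, come from \cite{Bri2,BZ}. We make two changes. The lamplighters walk on finite cycles, so that each factor stops contributing at a prescribed time. They also carry counters of prescribed size, which play the role of the $\Z$-valued lamps of \cite{AV}.

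\subsection{Permutational wreath products.}

Let a group $G$ act on the right on a set $S$ with base point $o$, and let $p\ge2$. An element of $(\Z/p)\wr_SG$ consists of an element of $G$ and a finitely supported function $S\to\Z/p$, whose values we call \textbf{counters}. Let $z$ be the generator of the counter at $o$. When a word is read from left to right, a letter $z$ that follows a prefix with image $y\in G$ adds $1$ to the counter at $oy^{-1}$. The \textbf{size} of a counter is its distance to $0$ in the cycle $\Z/p$.

A \textbf{switch} is the random element $z^\xi$, where $\xi=-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Given a symmetric walk $Y_n=\sigma_1\cdots\sigma_n$ on $G$, the \textbf{switch-walk-switch} walk has steps $\zeta_j\sigma_j\zeta_j'$, where the $\zeta_j,\zeta_j'$ are independent switches.

\subsection{The groups $\Delta$.}

Let $\Lambda=\langle z\rangle$ be $\Z$ or $\Z/2$. Let $A_0=\langle a_1,a_2,a_3\rangle$ and $B=\langle b_1,b_2,b_3\rangle$ be copies of $(\Z/2)^3$, and let $A=\Lambda\times A_0$. The parameters of the construction are powers of two $2\le k_1<k_2<\cdots$, even integers $q_s\ge4$ and integers $p_s\ge2$. If $\Lambda=\Z/2$ we require $p_s=2$.

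Let $V_s=\{1,\dots,q_s\}^3$, with base point $o=(1,1,1)$. Let $a_i$ and $b_i$ act on the $i$-th coordinate by
$$
(2\ 3)(4\ 5)\cdots(q_s-2\ \ q_s-1)\qquad\text{and}\qquad(1\ 2)(3\ 4)\cdots(q_s-1\ \ q_s)
$$
respectively. They generate a transitive group $P_s$, which is a product of three dihedral groups of order $2q_s$ and has abelianization $A_0\times B$. Put
$$
\Gamma_s=(\Z/p_s)\wr_{V_s}P_s .
$$
Since $A_0$ fixes $o$, both $A$ and $B$ map homomorphically to $\Gamma_s$. If $\gamma\in\Gamma_s$ is written as a product of elements of $A\cup B$, let $\alpha(\gamma),\beta(\gamma)\in\Gamma_s$ be the products of the factors from $A$ and from $B$ respectively. They depend only on $\gamma$, being determined by the sum of its counters and its image in $A_0\times B$.

A \textbf{letter} is an element of $A\cup B$ or one of two symbols $t^{\pm1}$. A word moves a \textbf{cursor} on $\Z$, which starts at $0$ and is shifted by $\pm1$ by the letter $t^{\pm1}$. The word defines an element of each of the lamplighter groups
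$$
\Delta_0=(A\times B)\wr\Z,\qquad\Delta_s=\Gamma_s\wr(\Z/2k_s)\quad(s\ge1)
$$
as follows. Suppose the cursor is at $y$. In $\Delta_0$, a letter of $A\cup B$ multiplies the lamp at $y$. In $\Delta_s$, a letter of $A$ multiplies the lamp at $y$, and a letter of $B$ multiplies the lamp at $y+k_s$. Here positions are taken modulo $2k_s$, and multiplication is on the right.

Let $\Delta$ be the subgroup of $\prod_{s\ge0}\Delta_s$ formed by the images of all words. It is infinite and solvable of derived length at most $4$. We use the generators $t,z,a_i,b_i$. The \textbf{weight} of a letter of $A$ is the length of its $\Lambda$-component, and all other letters have weight $0$. Thus a word with $Q$ letters and total weight $Z$ represents an element of length at most $3Q+Z$.

Our walk $X_n$ on $\Delta$ has steps $\zeta_j\sigma_j\zeta'_j$, where $\zeta_j,\zeta_j'$ are switches and $\sigma_j$ is uniform on the nine letters $e,t^{\pm1},a_i,b_i$.

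The following lemma allows us to adjust one factor without disturbing the others. Call a word in $A\cup B$ \textbf{balanced} if its letters from $A$ have trivial product in $A$ and its letters from $B$ have trivial product in $B$.

\begin{lemma}\label{l:isolate}
Let $s,m\ge1$. For each $x\in\Z/2k_s$ let $w_x$ be a balanced word with at most $m$ letters, and let $Z$ be the sum of the weights of these words. Then there is a word with $O(k_sm)$ letters and weight at most $2Z$ whose image in $\Delta_s$ has lamps $(w_x)$ and cursor $0$, and whose image in $\Delta_r$ is trivial for every $r\ne s$.
\end{lemma}

\begin{proof}
Write $k=k_s$ and identify $\Z/2k$ with the integers in $[0,2k)$. It suffices to treat separately the lamps in each of the two halves $I=[0,k)$ and $I=[k,2k)$. For $x\in I$ let $x'=x\pm k$ be the corresponding point of the other half. Inserting identity letters, write $w_x=\alpha_{x,1}\beta_{x,1}\cdots\alpha_{x,m}\beta_{x,m}$ with $\alpha_{x,j}\in A$ and $\beta_{x,j}\in B$.

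Let $\mathsf a_j$ be a word that sweeps the cursor across $[0,2k)$ and back to $0$, reading $\alpha_{x,j}$ at $x$ and $\alpha_{x,j}^{-1}$ at $x'$ for each $x\in I$. Let $\mathsf b_j$ be a similar sweep that reads $\beta_{x,j}$ at $x'$. We claim that $\mathsf a_1\mathsf b_1\cdots\mathsf a_m\mathsf b_m$ has the required effect.

In $\Delta_s$ the lamp at $x$ becomes $w_x$, and the lamp at $x'$ becomes $\prod_j\alpha_{x,j}^{-1}=e$. If $1\le r<s$, then $x\equiv x'$ modulo $2k_r$. So every $\mathsf a_j$ is trivial in $\Delta_r$, and $\mathsf b_1\cdots\mathsf b_m$ is trivial by balance. If $r>s$, then the cursor stays in $[0,k_r)$, so no lamp of $\Delta_r$ receives letters of both kinds. In this case, as for $r=0$, all the lamp operations commute, and their product is trivial by balance.
\end{proof}

\section{Bounds on $\ev|X_n|$ and $H(X_n)$ for $\Delta$.}\label{s:bounds}

All implicit constants in this section are absolute. The first lemma is a variant of the lower bounds in \cite{AV,A}. It is phrased in terms of resistance rather than return times, which suits finite sets $S$.

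\begin{lemma}\label{l:lower}
Consider a switch-walk-switch walk on $(\Z/p)\wr_SG$, and view $S$ as a network whose conductances are the transition probabilities of $oY_n$. Let $S'\subset S$ be a finite set all of whose points have effective resistance at most $R_0$ to $o$. If $n\ge1$ and $R\ge R_0+(n+1)/|S'|$, then at time $n$ the entropy is $\succeq n/R$ and the expected total size of the counters is $\succeq(n/R)\min\{\sqrt R,p\}$.
\end{lemma}

\begin{proof}
Let $u$ be uniform in $S'$ and independent of the walk. The expected number of visits of $oY_j$ to $o$ before it hits $u$ is at most $R_0$. By symmetry of the transition probabilities, the expected number of visits in the $n+1$ instants starting at the hitting time is at most $(n+1)/|S'|$. Hence $\sum_{j=0}^n\pr(oY_j=o)\le R$.

Let $N_v=\#\{0\le j\le n:oY_j^{-1}=v\}$. Then $\sum_vN_v=n+1$ and
$$
\ev\sum_vN_v^2=\sum_{i,j=0}^n\pr(oY_{|i-j|}=o)\le2(n+1)R .
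$$
Therefore
\begin{equation}\label{e:visits}
\ev\sum_vN_v\mathbf 1_{\{N_v\le4R\}}\ge\frac{n+1}2 .
\end{equation}
Given $Y_0,\dots,Y_n$, the counters are independent, and the one at $v$ has received at least $N_v$ switches. If $N_v\ge1$, each atom of its law is at most $\min\{\frac12,\frac1p+O(N_v^{-1/2})\}$. So its entropy is at least $\log2$ and its expected size is $\succeq\min\{\sqrt{N_v},p\}$. When $N_v\le4R$, these two quantities are $\succeq N_v/R$ and $\succeq(N_v/R)\min\{\sqrt R,p\}$ respectively. Now sum over $v$ and use \eqref{e:visits}.
\end{proof}

The contributions of the factor $\Delta_s$ are described by the functions
$$
g_s(n)=\min\Big\{\frac n{k_s},\,k_sq_s^3\Big\},\qquad
f_s(n)=\min\Big\{\sqrt{ng_s(n)},\,p_sg_s(n)\Big\}.
$$
Note that $g_s\le f_s$. Let $\lambda(n)=n^{1/2}$ if $\Lambda=\Z/2$ and $\lambda(n)=n^{3/4}$ if $\Lambda=\Z$, and put
$$
\Sigma_g(n)=\sqrt n+\sum_{s\ge1}g_s(n),\qquad\Sigma_f(n)=\lambda(n)+\sum_{s\ge1}f_s(n).
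$$

\begin{proposition}\label{p:bounds}
For all $n\ge1$ and $\theta\in(0,1]$, the walk on $\Delta$ satisfies
\begin{align*}
\sup_sf_s(n)&\preceq L(n)\preceq\Sigma_f(n),\\
\sup_sg_s(n)&\preceq H(n)\preceq\Sigma_g(n)\log\frac2\theta+\theta\,\Sigma_f(n).
\end{align*}
\end{proposition}

\begin{proof}
\emph{Lower bounds.} The image of the walk in $\Delta_s$ is a switch-walk-switch walk with counters in $\Z/p_s$, indexed by $S_s=(\Z/2k_s)\times V_s$ with base point $(0,o)$. Here $t$ adds $1$ to the first coordinate. The $a_i$ act on the second coordinate when the first is $0$, and the $b_i$ do so when the first is $k_s$. So the graph of $S_s$ is obtained from the grid $V_s$ by replacing each vertex with a cycle of length $2k_s$.

Effective resistances in three-dimensional cubic grids are bounded by an absolute constant \cite[Chapter 2]{LyP}. Given $(x,v)\in S_s$, take a unit flow $\iota$ of bounded energy from $o$ to $v$ in $V_s$. Complete it along the cycles to a unit flow from $(0,o)$ to $(x,v)$. On the cycle that replaces $u$, this requires at most $\mathbf 1_{\{u\in\{o,v\}\}}+\sum_{e\ni u}|\iota(e)|$ on each edge. The resulting energy is $O(k_s)$. Thus Lemma \ref{l:lower} applies with $S'=S_s$ and
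$$
R\asymp k_s+\frac n{k_sq_s^3}\asymp\frac n{g_s(n)} .
$$
A generator changes the total size of the counters by at most $1$, so both lower bounds follow.

For the upper bounds we represent $X_n$ by a random word with $Q$ letters and weight $Z$ such that
\begin{equation}\label{e:word}
\ev Q\preceq\Sigma_g(n),\qquad\ev Z\preceq\Sigma_f(n).
\end{equation}
We use the following consequence of the Cauchy--Schwarz inequality. If $2n$ independent switches are distributed in a fixed way among $N$ counters, in $\Z$ or in $\Z/p$, then the expected total size is at most $\sqrt{2nN}$.

\emph{The factor $\Delta_0$.} Let $W$ be the word formed by the first $n$ steps, and let $\rho$ be the number of integers visited by its cursor, so that $\ev\rho\preceq\sqrt n$. Let $W_0$ be a word with the same image in $\Delta_0$, formed as follows. It writes the $A$-components of all lamps in one sweep, writes the $B$-components in a second sweep, and then moves the cursor to its final position. It has $O(\rho)$ letters. Its expected weight is at most $\ev\rho$ if $\Lambda=\Z/2$ and at most $\ev\sqrt{2n\rho}$ if $\Lambda=\Z$, hence $\preceq\lambda(n)$ in both cases.

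Fix $s\ge1$, and let $(\gamma_x)$ be the lamps of $W$ in $\Delta_s$. The image of $WW_0^{-1}$ in $\Delta_s$ has cursor $0$ and lamps
\begin{equation}\label{e:error}
\gamma_x\,\beta(\gamma_x)^{-1}\alpha(\gamma_x)^{-1}.
\end{equation}

\emph{The factor $\Delta_s$.} Cut $W$ each time the cursor reaches distance $k_s/2$ from its position at the previous cut (initially, from $0$). Let $M_s$ be the number of cuts. The cursor is a martingale with variance at most $n$ at time $n$, and its increments between stopping times are orthogonal. Hence $\ev M_s\le4n/k_s^2$. With $m_s=\min\{M_s,q_s^3\}$ this gives
\begin{equation}\label{e:ms}
k_s\,\ev m_s\le4g_s(n).
\end{equation}
Within one piece of $W$, the positions at which letters of $A\cup B$ are read differ by less than $k_s$, so no lamp receives letters of both kinds. Thus each $\gamma_x$ is a product of at most $M_s+1$ elements of $A\cup B$. In particular \eqref{e:error} is trivial if $M_s=0$, which holds for all but finitely many $s$.

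Suppose $M_s\ge1$, and write $\gamma_x=(\phi,\pi)$ with $\phi:V_s\to\Z/p_s$ and $\pi\in P_s$. There is a word in $A_0\cup B$ with $O(m_s)$ letters that represents $\pi$, such that each point of the support of $\phi$ is carried to $o$ by some prefix. Indeed, if $M_s\le q_s^3$ we delete the powers of $z$ from the product just found. Otherwise we take a path in the Cayley graph of $P_s$ that visits every vertex and ends at $\pi$.

Insert one power of $z$ for each point of the support of $\phi$. This yields a word for $\gamma_x$ whose weight is the total size of $\phi$. Appending one letter of $B$ and one of $A$ makes it a balanced word for \eqref{e:error}, and at most doubles the weight. By Lemma \ref{l:isolate}, the $\Delta_s$-component of $WW_0^{-1}$ is represented by a word $W_s$ that is trivial in all other factors. It has $O(k_sm_s)$ letters and weight at most $4Z_s$, where $Z_s$ is the total size of the counters of $X_n$ in $\Delta_s$.

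Since $A_0$ fixes $o$, each piece of $W$ applies switches to at most one counter of each lamp. So on the event $M_s\ge1$ at most $4k_sm_s$ counters receive switches. Both $M_s$ and the assignment of switches to counters are determined by the $\sigma_j$. Conditioning on these, and then using Jensen's inequality and \eqref{e:ms}, we get
$$
\ev\big[Z_s\mathbf 1_{\{M_s\ge1\}}\big]\le\ev\min\big\{\sqrt{8nk_sm_s},\,4p_sk_sm_s\big\}\preceq f_s(n).
$$
The product of the words $W_s$ with $M_s\ge1$, followed by $W_0$, represents $X_n$ and satisfies \eqref{e:word}.

\emph{Conclusion.} The speed bound follows from $|X_n|\le3Q+Z$ and $\Sigma_g\le\Sigma_f$. For the entropy, the sum of $e^{-\theta\cdot\mathrm{weight}}$ over all letters is at most $10+8(1+2/\theta)\le34/\theta$. So the numbers $(\theta/68)^Qe^{-\theta Z}$ sum to at most $1$ over all non-empty words. Gibbs' inequality gives $H(n)\le\log(68/\theta)\,\ev Q+\theta\,\ev Z$.
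\end{proof}

\section{The two extreme constructions.}\label{s:extremes}

Following the strategy of \cite{A}, we build one walk with large entropy for its speed and one with small entropy, and later take their product.

\begin{theorem}\label{t:extremes}
Let $f$ be admissible.
\begin{enumerate}[(1)]
\item If $f(n)\succeq\sqrt n$, there is a random walk on a solvable group with $L\asymp H\asymp f$.
\item If $f(n)\succeq n^{3/4}$, there is a random walk on a solvable group with $L\asymp f$ and $H\preceq D\log(2+f/D)$.
\end{enumerate}
In both cases the step distribution gives positive mass to the identity.
\end{theorem}

The parameters come from a version of the standard discretization of concave functions (compare the approximation used in \cite{BZ}). Note that admissible functions are locally Lipschitz.

\begin{lemma}\label{l:discretize}
Let $f$ be admissible, with $f(x)\to\infty$ and $x/f(x)\to\infty$. Let $1=T_1\le U_1<T_2\le U_2<\cdots$, where $T_{s+1}$ is the least $x$ such that
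\begin{equation}\label{e:next}
f(x)\ge2f(U_s)\qquad\text{and}\qquad\frac x{f(x)}\ge\frac{2U_s}{f(U_s)} .
\end{equation}
Put $\varphi_s(x)=\min\{xf(T_s)/T_s,\ f(x),\ f(U_s)\}$. Then $f/2\le\sup_s\varphi_s\le\sum_s\varphi_s\le5f$.
\end{lemma}

\begin{proof}
The values $f(U_s)$ at least double with $s$, and the slopes $f(T_s)/T_s$ at least halve. So the terms with $U_s<x$ sum to at most $2f(x)$, and so do the terms with $T_s>x$. At most one term remains, which proves the upper bound.

We have $T_s\to\infty$, and $\varphi_s=f$ on $[T_s,U_s]$. Let $x\in[U_s,T_{s+1}]$. By continuity, one of the inequalities \eqref{e:next} is an equality at $T_{s+1}$. If it is the first, then $f(x)\le2f(U_s)=2\varphi_s(x)$. If it is the second, then $f(x)\le xf(U_s)/U_s=2\varphi_{s+1}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:extremes}]
Note that $D(n)\ge f(x)^2/x$ for all $x\le n$. If $x/f(x)$ is bounded, then $f(n)\asymp n\preceq D(n)$. Both clauses then hold for a lazy walk on $(\Z/2)\wr\Z^3$, which has linear speed and entropy \cite{KV}. So assume $x/f(x)\to\infty$. We apply Lemma \ref{l:discretize} with the following choices.
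\begin{enumerate}[(1)]
\item For the first clause take $\Lambda=\Z/2$, $g=f$, $U_s=T_s$ and $p_s=2$.
\item For the second take $\Lambda=\Z$ and $g(x)=f(x)^2/x$. Let $U_s$ be the first $x>T_s$ at which $g(x)$ equals $2g(T_s)$ or $g(T_s)/2$. It exists because $g\to\infty$. Take $p_s=\lceil2f(U_s)/g(T_s)\rceil$, noting that $f(U_s)\ge f(T_s)\ge g(T_s)$.
\end{enumerate}
In both cases $g(x)\succeq\sqrt x$, and $T_s/g(T_s)$ starts at $1$ and at least doubles with $s$. Let $k_s$ be the power of two in $[2T_s/g(T_s),4T_s/g(T_s))$. These are strictly increasing, and $k_s\preceq g(T_s)$. Let $q_s\ge4$ be the least even integer with $k_sq_s^3\ge g(T_s)$. Then $k_sq_s^3\asymp g(T_s)$, so uniformly in $s$ and $n$,
\begin{equation}\label{e:gs}
g_s(n)\asymp g(T_s)\min\{1,n/T_s\}.
\end{equation}

In the first case \eqref{e:gs} gives $f_s\asymp g_s\asymp\varphi_s$. The claim follows from Lemma \ref{l:discretize} and Proposition \ref{p:bounds} with $\theta=1$.

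In the second case \eqref{e:gs} gives
$$
f_s(n)\asymp\min\Big\{\frac{nf(T_s)}{T_s},\ \sqrt{ng(T_s)},\ f(U_s)\Big\}.
$$
The minimum is $nf(T_s)/T_s$ for $n\le T_s$. By the choice of $U_s$ it is comparable to $f(n)$ on $[T_s,U_s]$, and to $f(U_s)$ for $n\ge U_s$. Thus $f_s\asymp\varphi_s$, and so $L\asymp\Sigma_f\asymp f$.

It remains to bound $\Sigma_g$. The variation of $g$ on $[T_s,U_s]$ is at least $g(T_s)/2$, and these intervals are disjoint. So the terms $g_s(n)$ with $U_s\le n$ sum to $O(D(n))$. At most one $s$ has $T_s\le n<U_s$, and for it $g(T_s)\le D(n)$. The terms with $T_s>n$ are comparable to $n(f(T_s)/T_s)^2$, so they sum to $O(g(n))$. Finally $\sqrt n\preceq g(n)\le D(n)$. Hence $\Sigma_g\preceq D$, and Proposition \ref{p:bounds} with $\theta=D/(D+f)$ gives $H\preceq D\log(2+f/D)$.
\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:speed}.}\label{s:proof}

We first establish the necessary conditions. Let $\mu^n$ denote the law of $X_n$. We use the standard fact that $H$ is non-decreasing and concave, with $H(0)=0$ \cite{KV}, and we extend $H$ to the reals by linear interpolation.

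\begin{lemma}\label{l:admissible}
The speed and the entropy of any random walk are equivalent to admissible functions.
\end{lemma}

\begin{proof}
The function $H/H(1)$ is admissible. For the speed, let $j\le m$, and let $U,V,V'$ be independent with laws $\mu^{m-j},\mu^j,\mu^j$. By symmetry,
$$
L(2j)=\ev|(UV)^{-1}UV'|\le2L(m).
$$
Since $L$ is subadditive and bounded below for $m\ge1$, we get $L(n)\preceq L(m)$ for $n\le m$, and then $L(n)\preceq(n/m)L(m)$ for $n\ge m$. So $L$ is equivalent to $x\mapsto\sup_{n\ge1}L(n)\min\{1,x/n\}$, which is a multiple of an admissible function.
\end{proof}

The next lemma strengthens the last inequality in \eqref{e:classical}. The comparison of increments in its proof is due to Erschler and Karlsson \cite{EK} (see also \cite{Gou}). We combine it with Hardy's inequality.

\begin{lemma}\label{l:hardy}
Every random walk satisfies $\sum_{j=1}^nL(j)^2/j^2\preceq H(n)$.
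\end{lemma}

\begin{proof}
Let $\delta_n=H(n+1)-H(n)$. This is the average, over $s$ with law $\mu$, of the relative entropy of the translate $s\mu^n$ with respect to $\mu^{n+1}$. By Pinsker's inequality,
$$
\sum_s\mu(s)\|s\mu^n-\mu^{n+1}\|_1\le\sqrt{2\delta_n}.
$$
Suppose the steps have length at most $r$. Using the symmetry $(u,x)\mapsto(u^{-1},ux)$,
\begin{align*}
L(n+2)-L(n)&=\frac12\sum_{u,x}\mu^2(u)\big(\mu^n(x)-\mu^n(ux)\big)\big(|ux|-|x|\big)\\
&\le r\sum_{s,s'}\mu(s)\mu(s')\|s\mu^n-s'\mu^n\|_1\le2r\sqrt{2\delta_n}.
\end{align*}
As $\delta_0>0$, it follows that $L(j)\preceq\sum_{i<j}\sqrt{\delta_i}$. Hardy's inequality now gives
$$
\sum_{j=1}^n\frac{L(j)^2}{j^2}\preceq\sum_{j=1}^n\Big(\frac1j\sum_{i<j}\sqrt{\delta_i}\Big)^2\le4\sum_{i<n}\delta_i=4H(n).
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:speed}]
Necessity follows from Lemma \ref{l:admissible} and \eqref{e:classical}. Sufficiency is Theorem \ref{t:extremes}(1).
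\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) Apply the first clause of Theorem \ref{t:extremes} to $h$ and the second to $f$, and run the two walks independently. Both step distributions give positive mass to the identity, so the joint steps generate the direct product. Speeds and entropies add. Hence $L\asymp h+f\asymp f$, and
$$
h\preceq H\preceq h+D\log(2+f/D)\preceq h .
$$

(2) Let $g(x)=f(x)^2/x$. Since $xg(x)$ is non-decreasing and $g(x)/x$ is non-increasing, $|g'(x)|\le g(x)/x$ almost everywhere. So the variation of $g$ on $[j,j+1]$ is at most $f(j)^2/j^2$, which gives the first inequality. The other two follow from Lemma \ref{l:hardy} and \eqref{e:classical}.

(3) Let $N_i=2^{2^i}$ for $i\ge1$. Define $g(x)=\sqrt x$ on $[1,4]$ and
$$
g(x)=\min\big\{x/\sqrt{N_i},\,N_i\big\}\qquad\text{on }[N_i,N_i^2].
$$
Then $g$ is admissible and $g(x)\ge\sqrt x$. So $f(x)=\sqrt{xg(x)}$ is admissible, $f(x)\ge x^{3/4}$, $f(x)/\sqrt x$ is non-decreasing, and $D=g$. Since $g=N_i$ on $[N_i^{3/2},N_i^2]$, clause (2) shows that a realized pair $(f,h)$ satisfies, at $n=N_i^2$,
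$$
h(n)\succeq\sum_{j\le n}\frac{g(j)}j\succeq N_i\log N_i\asymp D(n)\log\Big(2+\frac{f(n)}{D(n)}\Big).
$$
\end{proof}

In particular, the pair $(f,g)$ in the last proof consists of admissible functions above $\sqrt n$ and satisfies \eqref{e:classical}, yet it is not realized.

\section{Entropy $\sqrt n$ and the proof of Theorem \ref{t:edge}.}\label{s:edge}

We construct an action on a long path such that no word can carry many points from one end to the other. Bounding growth by counting traverses of palindromic segments is the method of Nekrashevych \cite{Nek} and of Bartholdi, Nekrashevych and Zheng \cite{BNZ}. The new step is to place many independent random segments in series and control all words at once by a union bound.

The notation of this section is independent of that used for $\Delta$. Fix a large integer $J$, and let $K=2^J$ and $B=\F_2^J$. Words are over the alphabet $\{a\}\cup B$.

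\subsection{A line that is hard to traverse.}

A sequence $\psi_1,\dots,\psi_{N-1}$ of non-zero linear functionals on $B$ defines a \textbf{line} with points $1,\dots,2N$. The letter $a$ exchanges $2i-1$ and $2i$ for every $i$. A letter $b\in B$ exchanges $2i$ and $2i+1$ whenever $\psi_i(b)=1$, and fixes all other points.

A \textbf{traverse} of a segment by a word is an occurrence of a subword that carries one endpoint to the other, with all intermediate positions strictly between them. Two left-to-right traverses of the same segment cannot begin at the same letter.

Let $\chi_1,\dots,\chi_J$ be independent uniform non-zero functionals. Define sequences by $\Psi_0=\emptyset$ and $\Psi_j=(\Psi_{j-1},\chi_j,\Psi_{j-1})$, and let $\tube_j$ be the line defined by $\Psi_j$. It has $2^{j+1}$ points. (These are Schreier graphs of the kind that occur for Grigorchuk groups.) We call $\tube_J$ a \textbf{random tube}.

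\begin{lemma}\label{l:tube}
For every word $u$, the expected number of left-to-right traverses of a random tube is at most $2|u|/K$.
\end{lemma}

\begin{proof}
A traverse must begin with $a$. Fix an occurrence of $a$ in $u$, and let $E_j$ be the event that a left-to-right traverse of $\tube_j$ begins there. Since $\Psi_j$ is a palindrome, the folding $x\mapsto\min\{x,2^{j+1}+1-x\}$ from $\tube_j$ to $\tube_{j-1}$ commutes with all letters. A point of $\tube_j$ changes halves exactly when its image is at the right end of $\tube_{j-1}$ and a letter $b$ with $\chi_j(b)=1$ is read.

Starting at the chosen letter, follow the point $1$ in $\tube_{j-1}$ until it first returns to $1$ or the word ends. Let $b^*$ be the sum of the letters of $B$ read while it is at the right end. Then $b^*$ depends only on $\chi_1,\dots,\chi_{j-1}$, and $b^*\ne0$ implies $E_{j-1}$. On $E_j$ the traverse ends precisely at this first return, after an odd number of changes of half, so $\chi_j(b^*)=1$. A given non-zero vector is sent to $1$ by $K/2$ of the $K-1$ non-zero functionals. Hence $\pr(E_j)\le\frac{K/2}{K-1}\pr(E_{j-1})$, and
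$$
\pr(E_J)\le\frac1K\Big(1-\frac1K\Big)^{-J}\le\frac2K .
$$
Summing over the starting letters proves the lemma.
\end{proof}

\begin{proposition}\label{p:line}
There is a line with $d=2JK^3$ points such that every word $w$ traverses it at most $\eta|w|$ times, counting both directions, where $\eta=216J/K$.
\end{proposition}

\begin{proof}
Place $M=JK^2$ independent random tubes in a row, joined by arbitrary non-zero functionals. This is a line with $d=2KM$ points. Call a tube \textbf{bad} for a word $u$ if $u$ traverses it from left to right more than $2K$ times. By Lemma \ref{l:tube} this has probability at most $|u|/K^2$. So the number of bad tubes is binomial with mean at most $J|u|$, and the probability that it is at least $6J|u|$ is at most $(e/6)^{6J|u|}\le2^{-6J|u|}$. There are at most $2^{2Jl}$ words of length $l$, and $\sum_{l\ge1}2^{-4Jl}<1$. We may therefore fix the tubes so that
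\begin{equation}\label{e:bad}
\text{at most $6J|u|$ tubes are bad for $u$, for every word $u$.}
\end{equation}

For $0\le y<d$ let $\Phi_y(u)=\#\{x\le y:xu>y\}$. Since words act by permutations,
$$
\Phi_y(uv)\le\Phi_y(u)+\Phi_y(v),\quad|\Phi_{y+1}(u)-\Phi_y(u)|\le1,\quad\sum_x|xu-x|=2\sum_y\Phi_y(u).
$$
Let the $i$-th tube occupy the points $y_i+1,\dots,y_i+2K$. If it is not bad for $u$, then $\Phi_{y_i}(u)\le4K$, because each point counted either ends in the tube or has traversed it.

Let $u$ have length $K^2=2^{2J}$. For each $i$, halve $u$ repeatedly, stopping at subwords for which the $i$-th tube is not bad. No tube is bad for a single letter. The number of final pieces is one more than the number of subwords that were halved. The dyadic subwords of $u$ of length at least $2$ have total length $2JK^2$. By \eqref{e:bad}, the number of halvings, summed over $i$, is thus at most $12J^2K^2=12JM$. Subadditivity gives
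$$
\sum_i\Phi_{y_i}(u)\le4K(M+12JM)\le52JKM .
$$
Since $\Phi_y\le\Phi_{y_i}+2K$ for $y_i\le y<y_i+2K$, we obtain
\begin{equation}\label{e:displacement}
\sum_x|xu-x|\le4K(52JKM+2KM)\le108JKd .
\end{equation}

Finally, cut $w$ into blocks of length $K^2$ and a shorter remainder. During a traverse of the whole line, the displacements of the moving point over the complete blocks within the traverse add up to at least $d-1-2K^2\ge d/2$. Different traverses use different pairs of a block and a point. By \eqref{e:displacement}, the number of traverses is at most $(|w|/K^2)\cdot108JKd/(d/2)=\eta|w|$.
\end{proof}

\subsection{The group and its random walk.}

Fix the line of Proposition \ref{p:line}, with $J$ large enough that $\eta<1$, and fix a non-zero functional $\psi$ on $B$. We let the letters act on $\{1,\dots,d\}^{\mathbb N}$ by the recursive rule $(x\omega)g=(xg)(\omega g_x)$, where $xg$ is the action on the line. The elements $g_x$ are called the \textbf{sections} of $g$. All sections of $a$ are trivial, and for $b\in B$,
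$$
b_1=b,\qquad b_d=a^{\psi(b)},\qquad b_x=e\quad(1<x<d).
$$
Since $B$ fixes the points $1$ and $d$ of the line, this defines an action of the group $B$, and it fixes $o=111\cdots$. Let $G_0=\langle a,B\rangle$, and let $S$ be the orbit of $o$.

The set $S$ is infinite. Indeed, a shortest word $u$ carrying $1$ to $d$ has trivial section at $1$. So $ubu^{-1}$ fixes $1$ and has section $a^{\psi(b)}$ there. Hence every element of $G_0$ is the section at $1$ of an element fixing $1$, and $S$ properly contains $\{1\omega:\omega\in S\}$.

As in \cite{BE,Bri1}, we add lamps on this orbit and put
$$
G=(\Z/2)\wr_SG_0 .
$$
This group acts faithfully on $\{1,\dots,d\}^{\mathbb N}\times\Z/2$, with $z$ changing the last coordinate over $o$ only. The same recursive rule holds, with $z$ acting trivially on the line, $z_1=z$ and $z_x=e$ for $x>1$. Let $\tilde B=B\times\langle z\rangle$, and extend $\psi$ by $\psi(z)=0$. We measure length in the generators $\{a\}\cup\tilde B$.

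The steps of our walk are $\beta\alpha\beta'$, with independent factors, $\beta,\beta'$ uniform on $\tilde B$ and $\alpha$ uniform on $\langle a\rangle$. This is a switch-walk-switch walk. The element $X_n$ is an alternating product of $2n+1$ independent uniform elements of $\tilde B$ and $\langle a\rangle$.

The remaining arguments follow known lines. Growth is deduced from contraction as in \cite{Bar}, entropy is bounded by self-similarity as in \cite{BV,Kai,Bri1}, and speed is bounded below through growth as in \cite{E2}.

\begin{proof}[Proof of Theorem \ref{t:edge}]
\emph{Growth.} To compute the section of a word at $x$, follow $x$ along the line. Record each $b\in\tilde B$ read while the point is at $1$, and record $a^{\psi(b)}$ for each $b$ read while it is at $d$. Consecutive records from the same end merge into one generator. So $|g_x|$ is at most one more than the number of traverses made by $x$, and Proposition \ref{p:line} gives
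$$
\sum_{x=1}^d|g_x|\le\eta|g|+d .
$$
If $|g|\le r$, then after $j$ iterations the $d^j$ sections of level $j$ have total length at most $\eta^jr+2d^j$. Together with at most $d^j$ permutations of $\{1,\dots,d\}$, they determine $g$. Hence $\log\vol(r)\preceq\eta^jr+d^j$, uniformly in $j$. Choosing $j$ with $(d/\eta)^j\asymp r$ gives
$$
\log\vol(r)\preceq r^\kappa,\qquad\kappa=\frac{\log d}{\log(d/\eta)}=\frac{3J+O(\log J)}{4J+O(1)} .
$$
Thus $\kappa\to3/4$ as $J\to\infty$.

\emph{Lower bound on entropy.} Since $S$ is infinite and connected, it contains $\lceil\sqrt n\rceil$ points within distance $\sqrt n$ of $o$. Their resistance to $o$ is $O(\sqrt n)$, so Lemma \ref{l:lower} gives $H(n)\succeq\sqrt n$. As $H(n)\le\log\vol(3n)$, the growth of $G$ is superpolynomial.

\emph{Upper bound on entropy.} Follow a point $x$ through the $2n+1$ factors of $X_n$. Each factor makes it uniform on its current orbit under $\tilde B$ or $\langle a\rangle$. Number the orbits
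$$
\{1\},\ \{1,2\},\ \{2,3\},\ \dots,\ \{d-1,d\},\ \{d\}
$$
by $0,\dots,d$. The successive orbits then perform $2n$ steps of simple random walk, reflected at $0$ and $d$. Let $\tau_x$ be the number of its passages between $0$ and $d$. Unfolding to $\Z$ and using orthogonality of martingale increments gives $\ev\tau_x\le2n/d^2$.

Since $\tilde B$ fixes both ends, the factors from $\tilde B$ read there remain independent and uniform given the trajectory of $x$. So, conditionally, the section of $X_n$ at $x$ is an alternating product of at most $\tau_x+1$ independent uniform elements of $\tilde B$ and $\langle a\rangle$. Multiplying by independent factors does not decrease entropy, so this product has entropy at most $H(\tau_x/2+1)$. Its law is determined by the number of factors and the type of the first, which leaves $O(n)$ possibilities. Now $X_n$ is determined by its $d$ sections and a permutation. By concavity of $H$,
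$$
H(n)\le d\,H(n/d^2+1)+C\log(n+1)\le d\,H(n/d^2)+C'\log(n+1),
$$
with constants depending only on $J$. Consequently $d^{-j}H(d^{2j})$ is bounded in $j$, and $H(n)\preceq\sqrt n$.

\emph{Speed.} Conditioning on $|X_n|$ and using Jensen's inequality,
$$
\sqrt n\preceq H(n)\le\ev\log\vol(|X_n|)+\log(3n+1)\preceq L(n)^\kappa+\log(3n+1).
$$
Hence $L(n)\succeq n^{1/(2\kappa)}$, and $1/(2\kappa)\to2/3$ as $J\to\infty$.

The last assertion of the theorem follows by taking the direct product with the walk that Theorem \ref{t:extremes}(1) provides for $h$.
\end{proof}

\section{Open questions.}\label{s:open}

For $f(n)=n^\beta$ with $\frac34\le\beta<1$, Theorem \ref{t:main} realizes every admissible entropy between $n^{2\beta-1}\log n$ and $n^\beta$, and shows that $H\succeq n^{2\beta-1}$ is necessary. It does not decide the endpoint.

\begin{question}
Is $(n^\beta,n^{2\beta-1})$ realized for some $\beta\in[\frac34,1)$?
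\end{question}

Our joint construction needs $f\succeq n^{3/4}$ because, when $\Lambda=\Z$, the group $\Delta$ maps onto $\Z\wr\Z$. Below $n^{3/4}$, Theorem \ref{t:edge} does not prescribe the speed.

\begin{question}
Does Theorem \ref{t:main}(1) remain true for all admissible $f\succeq\sqrt n$, under the additional assumption $h\succeq\sqrt n$? In particular, is $(n^\beta,\sqrt n)$ realized for every $\beta\in(\frac12,\frac34)$?
\end{question}

Proposition \ref{p:line} achieves $\eta=d^{-1/3+o(1)}$. A line with $\eta=d^{-1/2+o(1)}$ would give growth exponents tending to $\frac23$ and speed exponents tending to $\frac34$, still with entropy $\sqrt n$. By \eqref{e:classical}, no smaller power of $d$ is possible.

\begin{question}
Are there lines with $d$ points and $\eta=d^{-1/2+o(1)}$?
\end{question}

\end{document}
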